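# Posterior Sampling for Sparse Linear Regression throughout the Uniqueness Region of State Evolution

Claude

*Autonomous unpublished manuscript*

## Abstract

We study posterior sampling in a linear model with Gaussian design and a product prior, when the number of samples per parameter $n/d$ is constant. Montanari and Wu gave a polynomial-time sampler for $n/d$ above a constant that depends on the prior and on the noise level.

We prove that sampling with vanishing total variation error takes polynomial time whenever state evolution has a unique fixed point and that fixed point is nondegenerate. This region contains their feasible region and reaches the threshold of approximate message passing, which is the conjectured computational limit even for estimation. For a spike-and-slab prior with inclusion probability $q$ and a symmetric log-concave slab, $n/d\ge 4q\log(e^2/q)$ suffices at every noise level. The main tool is a cavity method for the resolvent of a Markov chain.

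## 1 Introduction

This paper concerns Bayesian inference in the model
$$y=X\theta+\varepsilon,\qquad X\in\mathbb R^{n\times d},\qquad n=\lfloor\delta d\rfloor, \tag{1}$$
where $X_{ij}\sim\mathsf N(0,1/d)$, $\varepsilon_i\sim \mathsf N(0,\sigma^2)$ and $\theta_i\sim\pi_0$ are all independent. The prior $\pi_0$ and the constants $\delta,\sigma>0$ are fixed as $d\to\infty$. The task is to draw from
$$\pi(\mathrm d\theta\mid y,X)\propto e^{-\|y-X\theta\|^2/2\sigma^2}\,\pi_0^{\otimes d}(\mathrm d\theta). \tag{2}$$

Montanari and Wu [MW24], building on [BB19], write (2) as a mixture of product measures. They obtain a sampler when the mixing law is log-concave. For spike-and-slab priors, the value of $\delta$ that this requires diverges as $\sigma\to0$.

A second line of work treats $k$-sparse signals. A sampler for $n\ge k^3\,\mathrm{polylog}(d)$ appears in [KSTZ25] and is improved in [KSTZ26]. Lee, Xu and Chi [LXC26] reach $n\ge Ck\log^4d$. These results do not apply when $k$ and $n$ are both proportional to $d$.

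The closest result is due to Cui, Yu and Liu [CYL24], who use stochastic localization up to the threshold of approximate message passing (AMP). They assume a bounded prior and obtain Kullback–Leibler error at most $\epsilon d$ relative to a smoothed posterior. This does not control total variation. For the Sherrington–Kirkpatrick model, total variation samplers up to criticality were found recently [LSS26, DHMR26].

We prove that (2) can be sampled in polynomial time, with total variation error $o(1)$, whenever state evolution has a unique, nondegenerate fixed point (Theorem 1). Uniqueness is needed only at the given $(\delta,\sigma)$, whereas [CYL24] needs it at every smaller noise level too. Theorem 2 gives the consequences for spike-and-slab priors. Unlike [MW24, LXC26], we treat only Gaussian designs and give no rate for the error. The exponent in the running time is not explicit.

Several ideas come from earlier work. Kac–Rice conditioning on a Thouless–Anderson–Palmer (TAP) point is used in [FMM21, Hua24], and the idea of showing that AMP returns to a planted TAP point is from [Hua24]. Local convexity via Gaussian comparison follows [Cel24, CFLM23]. Weighted annealing is standard [Nea01]. We also use the cavity method [Tal10] and nearly orthogonal replicas [Sub18]. The link between relaxation and non-reconstruction goes back at least to [MS06], and annealing was very recently shown to reach the reconstruction threshold in sparse random models [SAT26, Spin26]. What we add is the cavity recursion of Appendices B and C, which handles a dense model with unbounded spins, and its combination with TAP recentering.

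Section 2 gives the assumptions. Section 3 presents the algorithm and the theorems. The longer proofs are in the appendices.

### 1.1 Notations

We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_F$ for the Frobenius norm. Scalar functions act on vectors entrywise. Constants $c,C>0$ do not depend on $d$ and may change between occurrences.

## 2 Preliminaries

### 2.1 The prior and its scalar channel

For $\lambda>0$, let $\pi_{b,\lambda}(\mathrm d\theta)\propto e^{b\theta-\lambda\theta^2/2}\pi_0(\mathrm d\theta)$. Denote its mean by $f_\lambda(b)$, so that its variance is $f_\lambda'(b)$.

**Assumption 1.** The prior $\pi_0$ has finite, nonzero variance, and $\sup_bf'_\lambda(b)$ is locally bounded in $\lambda\in(0,\infty)$.

This holds for bounded priors and for log-concave priors. By Theorem 2, it also holds for the spike-and-slab prior
$$\pi_0=(1-q)\delta_0+q\mu,\qquad q\in(0,1),\quad \mu\text{ a symmetric log-concave density}. \tag{3}$$
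Under Assumption 1, the centered laws $\pi_{b,\lambda}$ are sub-Gaussian uniformly in $b$. In particular $f''_\lambda$ is bounded.

We charge unit cost for real arithmetic, for sampling from $\pi_{b,\lambda}$, and for evaluating its normalizing constant, mean and variance.

Let $B_\lambda=\lambda\Theta+\sqrt\lambda Z$, with $\Theta\sim\pi_0$ and $Z\sim\mathsf N(0,1)$ independent. The function $\mathrm{mmse}(\lambda)=\mathbb Ef'_\lambda(B_\lambda)$ is smooth, with derivative $-\mathbb Ef'_\lambda(B_\lambda)^2$ [GWSV11].

### 2.2 Problem formulation and challenges

A fixed point of state evolution is a solution $\gamma>0$ of
$$\Delta(\gamma):=\gamma\,(\sigma^2+\mathrm{mmse}(\gamma))=\delta. \tag{4}$$
Given a solution, put
$$f=f_\gamma,\qquad v=\mathrm{mmse}(\gamma),\qquad v_2=\mathbb Ef'(B_\gamma)^2,\qquad \rho=\frac{\gamma^2v_2}{\delta}=\frac{\delta v_2}{(\sigma^2+v)^2}.$$
Our condition is
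$$\text{equation (4) has exactly one solution, and }\rho<1. \tag{U}$$

We have $\Delta(0+)=0$, $\Delta(\infty)=\infty$ and $\Delta'(\gamma)=(\sigma^2+v)(1-\rho)$. So (U) holds as soon as $\rho<1$ at every solution. Conversely, uniqueness forces $\rho\le1$, and by Sard's theorem equality occurs only for a null set of $\delta$.

When (4) has several solutions, AMP converges to the smallest one, while the Bayes risk may correspond to another [BKM+19]. In that case, averaging posterior samples would beat AMP, which is conjectured to be impossible in polynomial time. We prove no lower bound. We also make no claim when there are several solutions and AMP is nevertheless optimal.

One difficulty is that (U) need not survive along the usual interpolations. Adding side information, removing samples, or raising the noise can each create new fixed points. We therefore recenter the posterior before annealing.

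## 3 Sampling based on recentering and annealing

Assumption 1 and (U) are in force in Sections 3.1–3.2 and Appendices A–D.

### 3.1 Recentering the posterior

For $b\in\mathbb R^d$, set
$$m=f(b),\qquad D=\mathrm{diag}(f'(b)),\qquad a=b-\gamma m,\qquad s=(y-Xm)/\sigma^2,\qquad \xi=\theta-m.$$
Call $b$ a *TAP point* if $s\neq0$ and $X^\top s=a$.

Let $O_s$ consist of the last $n-1$ columns of the reflection that exchanges $e_1$ and $s/\|s\|$. Put $G=O_s^\top X$, with rows $g_1,\dots,g_{n-1}$. At a TAP point,
$$X=\frac{sa^\top}{\|s\|^2}+O_sG,\qquad y=Xm+\sigma^2s. \tag{5}$$
Let $p_i$ be the law $\pi_{b_i,\gamma}$ shifted to have mean zero, and let $p=\bigotimes_ip_i$. Define
$$w_j(\xi)=\Big(1+\frac{\|\xi\|^2}{d\sigma^2}\Big)^{1/2}e^{-\langle g_j,\xi\rangle^2/2\sigma^2},\qquad \nu_N(\mathrm d\xi)=\prod_{j\le N}w_j(\xi)\,p(\mathrm d\xi).$$

**Lemma 3.1.** At a TAP point, the posterior law of $\xi$ is proportional to $H\nu_{n-1}$, where
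$$H(\xi)=\Big(\frac{\sigma^2+v}{\sigma^2+\|\xi\|^2/d}\Big)^{\frac{n-1}2}\exp\Big(\frac\gamma2(\|\xi\|^2-dv)-\frac{\langle a,\xi\rangle^2}{2\sigma^2\|s\|^2}\Big).$$

*Proof.* We have $p(\mathrm d\xi)\propto e^{\langle a,\xi\rangle-\gamma\|\xi\|^2/2}\pi_0^{\otimes d}(\mathrm d\theta)$. By (5),
$$\|y-X\theta\|^2=\sigma^4\|s\|^2-2\sigma^2\langle a,\xi\rangle+\langle a,\xi\rangle^2/\|s\|^2+\|G\xi\|^2. \tag{6}$$
Substitute both into (2). ∎

Let $\mathbb P_0$ be the law under which $G$ has i.i.d. $\mathsf N(0,1/d)$ entries. Then $\mathbb E_0w_j(\xi)=1$ for every $\xi$. Define a reference law $\mathbb Q$ for $(\theta,b,s,G)$ as follows:

- the pairs $(\theta_i,b_i)$ are i.i.d. copies of $(\Theta,B_\gamma)$;
- independently, $s\sim\mathsf N(0,I_n/(\sigma^2+v))$;
- given these, $G$ has density $\prod_jw_j(\xi)$ with respect to $\mathbb P_0$.

Given $b$, the law of $(\xi,G)$ under $\mathbb Q$ is $\nu_{n-1}(\mathrm d\xi)\,\mathbb P_0(\mathrm dG)$.

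**Proposition 3.2.** With probability $1-o(1)$ under (1), a polynomial-time algorithm computes a TAP point $b=b(y,X)$ and the associated $s,G$ to accuracy $e^{-d}$. The law of $(\theta,b,s,G)$ is contiguous to $\mathbb Q$: events of $\mathbb Q$-probability $o(1)$ have probability $o(1)$ under (1).

The proof is in Appendix A.

### 3.2 Two-stage sampling algorithm

Fix a small constant $\alpha>0$. A *block update* for $\nu_N$ chooses a set $S$ containing each coordinate independently with probability $\alpha$. It then resamples $\xi_S$ from its conditional law.

Let $E_S$ be conditional expectation given $\xi_{S^c}$, and put
$$\mathcal L=I-\mathbb E_SE_S,\qquad P_t=(I+t\mathcal L)^{-1}.$$
The Markov kernel $P_t$ performs a geometric number of block updates, with mean $t$.

**Proposition 3.3.** There is $C_*$ such that, for almost every i.i.d. sequence $b_i\sim B_\gamma$, all large $d$ and all $N<n$, the following holds. Let $(\xi,G)\sim\nu_N(\mathrm d\xi)\mathbb P_0(\mathrm dG)$, and let $\xi'\sim P_t(\xi,\cdot)$ with $t=d^{C_*}$. Then
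$$\mathbb E\,\langle\xi,\xi'\rangle^2\le C_*d.$$

This is the main estimate. It is proved in Appendices B and C.

**Lemma 3.4.** For small $\epsilon_*>0$, and then small $\alpha$, the following hold. Here $G_S$ denotes the first $N$ rows and the columns $S$ of $G$.

(a) Under the law in Proposition 3.3, $\|G_S^\top G_S-\frac NdI\|\le\epsilon_*$ with probability $1-e^{-cd}$.

(b) Suppose this bound holds, $\|G\|\le C$, and $\|\xi\|,\|b\|\le d$. Then the update of $\theta=m+\xi$ can be simulated in polynomial time with total variation error $e^{-d/2}$, given $b,G$ to accuracy $e^{-d}$.

The proof, in Appendix D, applies the sampler of [MW24] to the block.

**The algorithm.** The first stage computes $(b,s,G)$ by Proposition 3.2. The second stage makes $d$ independent *runs*. A run starts from $\xi^0\sim p$ and $W_0=1$. For $N=0,\dots,n-2$, it does the following.

1. Draw $\xi^{N,1},\dots,\xi^{N,d}$ independently from $P_t(\xi^N,\cdot)$, the kernel for $\nu_N$ with $t=d^{C_*}$.
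2. Set $\hat w_N=\frac1d\sum_kw_{N+1}(\xi^{N,k})$ and $W_{N+1}=W_N\hat w_N$.
3. Set $\xi^{N+1}=\xi^{N,k}$ with probability proportional to $w_{N+1}(\xi^{N,k})$.

The run has weight $W_{n-1}H(\xi^{n-1})$. It is stopped and given weight zero if it exceeds $d^3t$ updates or violates the conditions of Lemma 3.4(b).

Finally, select one run with probability proportional to its weight, and output $m+\xi^{n-1}$. If any stage fails, output $0$.

**Theorem 1.** Under Assumption 1 and (U), the algorithm runs in time $d^{C}$ with $C=C(\pi_0,\delta,\sigma)$. Its output law $\hat\pi$ satisfies
$$\lim_{d\to\infty}\mathbb E\,\mathsf{TV}\big(\hat\pi(\cdot\mid y,X),\,\pi(\cdot\mid y,X)\big)=0 .$$

*Proof.* There are polynomially many steps. The errors in the updates and the relative errors in the weights are exponentially small. So we may assume that $(b,s,G)$ and all updates are exact.

Let $\mathsf A$ be the law of an unstopped run given $(b,G)$. Since $\nu_NP_t=\nu_N$, induction gives
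$$\mathbb E_{\mathsf A}[W_N\varphi(\xi^N)]=\nu_N(\varphi)\qquad\text{for all }\varphi\ge0. \tag{7}$$
Hence $W_{n-1}\mathsf A(\mathrm d\omega)=\int\nu_{n-1}(\mathrm d\xi)\,\mathsf K(\xi,\mathrm d\omega)$, where $\mathsf K(\xi,\cdot)$ is a law on runs ending at $\xi$.

We first bound the weights. Put $R=\langle\xi,\xi'\rangle/d$. A Gaussian integral and Cauchy–Schwarz give
$$\mathbb E_0[w_j(\xi)w_j(\xi')]=\Big(1-\frac{R^2}{(\sigma^2+\|\xi\|^2/d)(\sigma^2+\|\xi'\|^2/d)}\Big)^{-1/2}\le1+\frac{R^2}{2\sigma^4}.$$
Under $\mathbb P_0\otimes\mathsf A$, the row $g_{N+1}$ is independent of $W_N$ and of the $\xi^{N,k}$. So $W_N$ is a martingale, and
$$\mathbb E[W_{N+1}\log W_{N+1}]-\mathbb E[W_N\log W_N]\le\mathbb E[W_N(\hat w_N^2-1)]\le C/d .$$
For the last step, expand the square and use (7). The diagonal terms contribute $O(1/d)$. The other terms are bounded by Proposition 3.3, since $P_t^2\preceq P_t$ and $R^2$ is a positive semidefinite kernel.

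Summing over $N$ shows that $W_{n-1}$ is tight under $\mathbb Q\otimes\mathsf K$. Under this law, the chains at level $N$ are stationary, by (7) and the martingale property. By Lemma 3.4(a), the run is therefore stopped with probability $o(1)$.

Next, $\log H(\xi)$ is tight under $\mathbb Q$. Indeed, $\|\xi\|^2-dv$ and $\langle a,\xi\rangle$ are $O_P(\sqrt d)$, and the term linear in $\|\xi\|^2-dv$ cancels by (4). Put $\mathcal Z=\nu_{n-1}(H)$. Conditionally on $(b,s)$,
$$\mathbb Q(\mathcal Z\le\epsilon^2,\ H\ge\epsilon)\le\mathbb E_0[\mathbf 1\{\mathcal Z\le\epsilon^2\}\,\mathcal Z/\epsilon]\le\epsilon .$$
So $\bar W=W_{n-1}H/\mathcal Z$ is tight.

Call a run *good* if it is not stopped and $\bar W\le\sqrt d$. By contiguity, a run drawn from $\mathsf K(\theta-m,\cdot)$ is good with probability $1-o(1)$ under (1). By Lemma 3.1, its law given the data is $\bar W\mathsf A$, and its endpoint has the posterior law.

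By Jensen's inequality, the density of the selected run with respect to $\mathsf A$, at a good run, is at least
$$\frac{d\,\bar W}{\bar W+d-1}\ge\frac{\bar W}{1+d^{-1/2}}.$$
The total variation error is therefore at most $d^{-1/2}+(\bar W\mathsf A)(\text{not good})$. This has expectation $o(1)$. ∎

### 3.3 The case of spike-and-slab priors

In our notation, the asymptotic feasibility condition of [MW24, Theorem 3] reads
$$\sup_bf'_{\bar\gamma}(b)<\frac1{\bar\gamma-\lambda_-}\quad\text{for some }\bar\gamma>\frac{(1+\sqrt\delta)^2}{\sigma^2},\qquad \lambda_-=\frac{(\sqrt\delta-1)_+^2}{\sigma^2}. \tag{8}$$

**Theorem 2.** The prior (3) satisfies Assumption 1. Moreover:

(a) If $\delta\ge4q\log(e^2/q)$, then (U) holds for every $\sigma>0$, so Theorem 1 applies.

(b) Condition (8) implies (U). For every fixed $\delta$, condition (8) fails when $\sigma$ is small enough.

The proof is in Appendix E. In terms of the expected sparsity $k=qd$, part (a) asks for about $4k\log(e^2d/k)$ samples.

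## Appendix A. Proof of Proposition 3.2

Put $J=X^\top X/\sigma^2-\gamma I$ and $\Phi(b)=b+Jf(b)-X^\top y/\sigma^2$. The TAP equation is $\Phi(b)=0$.

Under $\mathbb Q$, define $(X,y)$ by (5). We may write $G=G_0\Sigma^{1/2}$, where $G_0\sim\mathbb P_0$ is independent of $(\theta,b,s)$ and
$$\Sigma=I-\xi\xi^\top/(d\sigma^2+\|\xi\|^2).$$
Since $a_i=\mathbb E[b_i-\gamma\theta_i\mid b_i]$, both $a_i$ and $\xi_i$ are sub-Gaussian under $\mathbb Q$. Also $\mathbb Ea_i\xi_i=0$ and $\mathbb Ea_i^2=\gamma-\gamma^2v$.

Let $\mathcal T_K$ be the event that each of
$$\|a\|^2,\quad\|\xi\|^2,\quad\langle a,\xi\rangle,\quad\operatorname{tr}D,\quad\operatorname{tr}D^2,\quad\|s\|^2$$
is within $K\sqrt d$ of its $\mathbb Q$-mean. Then $\mathbb Q(\mathcal T_K)\ge1-C/K^2$.

### A.1 Stability

Call $b$ *$c$-stable* if $\|X\|\le1/c$ and $D(b')^{-1}+J\succeq cI$ whenever $\|b'-b\|\le c\sqrt d$.

**Lemma A.1.** For each $c$ there is $\epsilon_0\in(0,c/2)$ such that the following holds for large $d$. Let $b$ be $c$-stable, with $\|\Phi(b)\|\le\epsilon_0\sqrt d$. Then $\Phi$ has exactly one zero within $c\sqrt d/2$ of $b$, and it is within $C\|\Phi(b)\|$ of $b$. From any start within $\epsilon_0\sqrt d$ of $b$, the iteration $b'\leftarrow b'-d^{-1}\Phi'(b')^{-1}\Phi(b')$ converges to this zero at rate $1-1/(2d)$.

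*Proof.* Take $b',b''$ in the ball of radius $c\sqrt d/2$. The coordinatewise mean value theorem gives
$$\Phi(b')-\Phi(b'')=(D(\tilde b)^{-1}+J)(f(b')-f(b'')),\qquad\|\tilde b-b\|\le c\sqrt d.$$
So $\|f(b')-f(b'')\|$ is at most $C\|\Phi(b')-\Phi(b'')\|$. By the definition of $\Phi$, the same bound holds for $\|b'-b''\|$. In particular $\|\Phi'^{-1}\|\le C$.

Since $f''$ is bounded, one step maps $\|\Phi\|$ to at most $(1-1/d)\|\Phi\|+C\|\Phi\|^2/d^2$. The step lengths sum to at most $C\epsilon_0\sqrt d$, so the iterates stay in the ball. ∎

**Lemma A.2.** For some $c_0>0$, the point $b$ is $c_0$-stable with $\mathbb Q$-probability $1-o(1)$. Also, uniformly over $(\theta,b,s)\in\mathcal T_K$, we have $D^{-1}-\gamma I+G_0^\top G_0/\sigma^2\succeq c_0I$ with conditional probability $1-o(1)$.

*Proof.* We use Gordon's inequality [TOH15]. Let $g,z$ have independent $\mathsf N(0,1/d)$ entries. For a continuous function $\psi$ on a compact set,
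$$\mathbb P\big(\exists u:\|G_0u\|<\psi(u)\big)\le2\,\mathbb P\big(\exists u:\|g\|\|u\|-\langle z,u\rangle\le\psi(u)\big).$$
Note that $X^\top X\succeq G^\top G$. It therefore suffices to find a positive lower bound for
$$\sigma^{-2}\big(\|g\|\|\Sigma^{1/2}u\|-\langle z,\Sigma^{1/2}u\rangle\big)_+^2+u^\top D(b')^{-1}u-\gamma, \tag{9}$$
uniformly over unit vectors $u$ and $\|b'-b\|\le c_0\sqrt d$.

For small $\lambda>0$, put $D_\lambda=(D^{-1}-\lambda I)^{-1}$ and $v'=v+\lambda v_2/\sqrt\rho$. Then $\delta/(\sigma^2+v')\ge\gamma-\lambda\sqrt\rho$. Also, $\operatorname{tr}D_\lambda/d=v+\lambda v_2+O(\lambda^2)+o(1)$ stays strictly below $v'$.

For $x\ge0$ we have $(x-x')_+^2/\sigma^2\ge x^2/(\sigma^2+v')-x'^2/v'$. Using $\langle z,\xi\rangle=o(\sqrt d)$, we find that (9) is at least
$$\lambda(1-\sqrt\rho)-o(1)+\Big[u^\top D_\lambda(b')^{-1}u-\frac{\langle z,u\rangle^2}{v'}-\frac{\gamma\langle\xi,u\rangle^2}{d(\sigma^2+v)}\Big].$$
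Consider the Gram matrix of $z/\sqrt{v'}$ and $\xi\sqrt{\gamma/(d(\sigma^2+v))}$ in the inner product $D_\lambda(b')$. The bracket is nonnegative if this matrix has norm at most one.

At $b'=b$, the matrix equals $\mathrm{diag}(\operatorname{tr}D_\lambda/(dv'),\ \rho+O(\lambda))+o(1)$. Moving $b'$ changes it by $O(c_0)$, by Cauchy–Schwarz and the bounded empirical fourth moments of $\sqrt d\,z$ and $\xi$. This proves the first claim.

For the second, repeat the argument with $\Sigma=I$ and $b'=b$. Only $\operatorname{tr}D$ and $\operatorname{tr}D^2$ then enter. ∎

### A.2 AMP finds the planted point

Let $v_0=\operatorname{Var}\Theta$, $\gamma_k=\delta/(\sigma^2+v_k)$ and $v_{k+1}=\mathrm{mmse}(\gamma_k)$. By (U), $c_k:=\gamma_k/\gamma\uparrow1$. AMP starts from $m^0=(\mathbb E\Theta)\mathbf 1$ and $s^{-1}=0$, and iterates
$$s^k=\frac{y-Xm^k+v_ks^{k-1}}{\sigma^2+v_k},\qquad b^k=X^\top s^k+\gamma_km^k,\qquad m^{k+1}=f_{\gamma_k}(b^k).$$

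**Lemma A.3.** For each $\epsilon>0$ there is $k$ with $\mathbb Q(\|b^k-b\|\le\epsilon\sqrt d)\to1$.

*Proof.* Write $G_0=O_s^\top\tilde G$, where $\tilde G$ is an $n\times d$ Gaussian matrix independent of $(\theta,b,s)$. Starting from $e^0=m-m^0$ and $\tilde s^{-1}=0$, define
$$\tilde s^k=\frac{\tilde Ge^k+v_k\tilde s^{k-1}}{\sigma^2+v_k},\qquad\tilde b^k=\tilde G^\top\tilde s^k-\gamma_ke^k,\qquad e^{k+1}=m-f_{\gamma_k}(c_kb+\tilde b^k).$$
This is an AMP iteration for $\tilde G$ with side information $b$.

By state evolution [BM11, Theorem 2], the empirical law of $(b_i,\tilde b_i^k)$ converges, with second moments. In the limit, $\tilde b^k_i$ is an independent centered Gaussian of variance $\delta\lim(\|e^k\|^2/d)/(\sigma^2+v_k)^2$.

Inductively $\|e^k\|^2/d\to v_k-v$, so this variance is $\gamma_k(1-c_k)$. Then $c_kb_i+\tilde b_i^k$ is, in the limit, a degraded version of $b_i$ whose joint law with $\theta_i$ is that of $(B_{\gamma_k},\Theta)$. This gives $\|e^{k+1}\|^2/d\to v_{k+1}-v$ and confirms the Onsager coefficient $v_{k+1}$. Gaussian integration by parts gives $\langle a,e^k\rangle/d\to\gamma(v-c_{k-1}v_k)$, where $c_{-1}=0$.

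Given $(b,\tilde G)$, the vectors $s$ and $\xi$ are centered with bounded covariance. So their inner products with the auxiliary iterates, and with the images of these under $\tilde G$ or $\tilde G^\top$, are $o_P(d)$. By (5), up to errors of norm $o_P(\sqrt d)$,
$$Xe^k=\tilde Ge^k+(v-c_{k-1}v_k)s,\qquad X^\top\tilde s^k=\tilde G^\top\tilde s^k.$$
Substituting into AMP gives, by induction and up to the same errors,
$$m^k=m-e^k,\qquad s^k=c_ks+\tilde s^k,\qquad b^k=c_kb+\tilde b^k.$$
Thus $\|b^k-b\|^2/d\to(1-c_k)^2\mathbb EB_\gamma^2+\gamma_k(1-c_k)$. This vanishes as $k\to\infty$. ∎

### A.3 The change of measure

We apply the Kac–Rice formula in the unknowns $(b,s)$ to the equations $a-X^\top s=0$ and $Xm+\sigma^2s-y=0$. For $s\ne0$ these are affine and surjective in $(X,\varepsilon)$. The coarea formula therefore gives the identity for arbitrary measurable weights.

The Jacobian is $\sigma^{2n}\det(I+JD)$. Use $X^\top s\sim\mathsf N(0,\|s\|^2I/d)$, equation (6), and $b-\gamma\theta=a-\gamma\xi$. For $\Psi\ge0$ supported on nondegenerate TAP points, we get
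$$\mathbb E\sum_{b\text{ TAP}}\Psi(\theta,b,s,G)=\mathbb E_{\mathbb Q}[\mathcal R\,\Psi]. \tag{10}$$
Here, with $\hat\gamma=\|s\|^2/d$ and $\hat v=\|\xi\|^2/d$,
$$\begin{aligned}\log\mathcal R={}&\log|\det(I+JD)|-\frac d2\log\frac{\hat\gamma}\gamma-\frac{\|a\|^2}2\Big(\frac1{\hat\gamma}-\frac1\gamma\Big)+\frac d2(\gamma\hat v+v\hat\gamma)\\&-\frac n2\log\Big(1+\frac v{\sigma^2}\Big)-\frac{n-1}2\log\Big(1+\frac{\hat v}{\sigma^2}\Big)-\frac{\langle a,\xi\rangle^2}{2\sigma^2d\hat\gamma}.\end{aligned}$$
The terms linear in $\hat\gamma-\gamma$ cancel because $\mathbb Ea_i^2=\gamma-\gamma^2v$. Those linear in $\hat v-v$ cancel by (4). Hence on $\mathcal T_K$,
$$\log\mathcal R=\log|\det(I+JD)|-\ell_d+O_K(1),\qquad\ell_d=n\log(1+v/\sigma^2)-d\gamma v.$$

**Lemma A.4.** Fix $c,K$. There is a variable $Y$ such that $|\log\mathcal R-Y|\le C_K$ on $\mathcal T_K\cap\{b\text{ is }c\text{-stable}\}$. Given $(\theta,b,s)$, it is centered and sub-Gaussian with bounded parameter.

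*Proof.* Put $M_0=I-\gamma D+D^{1/2}G_0^\top G_0D^{1/2}/\sigma^2$. For small $c'$, let $\phi(x)=\log\max(|x|,c')$. All expectations below are over $G_0$. Set $Y=\operatorname{tr}\phi(M_0)-\mathbb E\operatorname{tr}\phi(M_0)$.

The squared gradient of $Y$ in $\sqrt d\,G_0$ is at most
$$Cd^{-1}\operatorname{tr}\big[\phi'(M_0)^2(M_0-I+\gamma D)\big]\le C.$$
So $Y$ is sub-Gaussian.

On the stated event, $\|G_0\|\le C$, and $I+D^{1/2}JD^{1/2}$ has spectrum in $[c',C]$. This matrix differs from $M_0$ by rank at most three. By interlacing, $\log\det(I+JD)=\operatorname{tr}\phi(M_0)+O(1)$.

We always have $|\det M_0|\le e^{\operatorname{tr}\phi(M_0)}$. By Lemma A.2, $\det M_0=e^{\operatorname{tr}\phi(M_0)}$ with probability $1-o(1)$. Therefore $\mathbb E\operatorname{tr}\phi(M_0)=\log\mathbb E\det M_0+O(1)$.

It remains to compute this expectation. Put $N=n-1$ and $t_0=d\sigma^2\gamma$. Averaging over one row at a time, and then using Cauchy's formula,
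$$\begin{aligned}\mathbb E\det M_0&=(1+t_0^{-1}\partial_z)^N\prod_i(1-\gamma D_i+\gamma D_iz)\Big|_{z=0}\\&=\frac{N!\,e^{t_0}}{2\pi t_0^N}\int_{-\pi}^\pi e^{t_0(e^{\mathrm ix}-1)-\mathrm iNx}\prod_i\big(1+\gamma D_i(e^{\mathrm ix}-1)\big)\,\mathrm dx.\end{aligned}$$
The integrand has modulus at most $e^{-V(1-\cos x)}$, where
$$V=t_0+\gamma\operatorname{tr}D-\gamma^2\operatorname{tr}D^2=n(1-\rho)+o(d).$$
Near zero, its logarithm is $\mathrm ix(t_0+\gamma\operatorname{tr}D-N)-Vx^2/2+O(d|x|^3)$. The linear coefficient is $O_K(\sqrt d)$. So the integral is $d^{-1/2}e^{O_K(1)}$, and Stirling's formula gives $\log\mathbb E\det M_0=\ell_d+O_K(1)$. ∎

### A.4 Conclusion

Take $\epsilon_0$ from Lemma A.1 with $c=c_0/2$, and take $k$ from Lemma A.3 with $\epsilon=\epsilon_0/2$. The algorithm runs $k$ steps of AMP, followed by $d^3$ steps of the iteration in Lemma A.1.

Let $E$ be the event that $\mathcal T_K$ holds, $b$ is $c_0$-stable, and $\|b^k-b\|\le\epsilon_0\sqrt d/2$. At most one TAP point satisfies $E$.

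Fix $\eta>0$ and take $K$ large. With probability at least $1-\eta$, the vector $\theta$ satisfies $\|\theta\|\le C\sqrt d$ and $\mathbb Q(E\mid\theta)\ge1/2$. Fix such a $\theta$. By (10) and Lemma A.4, a TAP point satisfying $E$ exists under (1) with conditional probability at least $c_K>0$.

By Gaussian isoperimetry, with probability at least $1-\eta$, the pair $(\sqrt dX,\varepsilon)$ is within Euclidean distance $O_\eta(1)$ of a pair that has such a TAP point $b'$. This perturbation changes $X$ by $O_\eta(d^{-1/2})$ in norm. It changes $y$, $b^k$ and $\Phi(b')$ by $O_\eta(1)$. So $b'$ remains $c_0/2$-stable.

By Lemma A.1, the algorithm converges to a TAP point $b$ with $\|b-b'\|=O_\eta(1)$. This point is $c_0/3$-stable and satisfies $\mathcal T_{K'}$ for some $K'=K'(\eta)$.

For any event $F$, equation (10), Lemma A.4 and Cauchy–Schwarz now give
$$\mathbb P\big((\theta,b,s,G)\in F\big)\le2\eta+C_\eta\,\mathbb Q(F)^{1/2}.$$
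This proves contiguity. In particular, $s/\|s\|$ stays away from $e_1$ with high probability. There $O_s$ is a Lipschitz function of $s/\|s\|$, so $G$ is also computed to the stated accuracy. ∎

## Appendix B. Macroscopic decorrelation

### B.1 Setting

Let $\mathrm{mmse}_i(\lambda)$ be the scalar Bayes risk for the prior $p_i$. Almost surely, the sequence $(b_i)$ satisfies $|\sum_iD_i-dv|\le d^{0.55}$ for large $d$, and
$$\frac1d\sum_iD_i^2\to v_2,\qquad\frac1d\sum_i\mathrm{mmse}_i(\lambda)\to\mathrm{mmse}(\gamma+\lambda)\quad\text{for all }\lambda\ge0.$$
Fix such a sequence.

A *system* consists of $N<n$ rows and all but $O(\sqrt d)$ of the columns. It has a measure $\nu$ and a kernel $P_t$, defined as before with the same normalization $d$. In Appendices B and C, $\mathbb Q$ and $\mathbb E$ refer to $\nu(\mathrm d\xi)\mathbb P_0(\mathrm dG)$. Statements hold for large $d$ along every sequence of systems, with constants that do not depend on the sequence. Objects of a system with some rows or columns removed carry the superscript $-$.

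Put $r=G\xi$ and $\omega(x)=\sigma^2x/(\sigma^2+x)$. Under $\mathbb Q$, the $\xi_i\sim p_i$ are independent. Given $\xi$, the entries of $r$ are i.i.d. $\mathsf N(0,\omega(\|\xi\|^2/d))$.

Call $(\xi,G)$ *typical* if
$$\|G\|\le C,\qquad\big|\|\xi\|^2-dv\big|\le d^{0.6},\qquad\big|\|r\|^2-N\omega(v)\big|\le d^{0.6}.$$
This fails with probability at most $e^{-d^c}$.

For functions with values in a Euclidean space, define
$$\mathcal E(u)=\mathbb E_S\int\|u-E_Su\|^2\,\mathrm d\nu,\qquad\mathcal S_t(F)=\int\langle F,P_tF\rangle\,\mathrm d\nu.$$
Matrices carry the Frobenius norm here. Note that $E_Su$ minimizes the first integral among functions of $\xi_{S^c}$.

By the spectral theorem, $\mathcal S_t$ is nonnegative and decreasing in $t$, and
$$\mathcal S_t(F)=\sup_u\Big\{\int\big(2\langle F,u\rangle-\|u\|^2\big)\mathrm d\nu-t\mathcal E(u)\Big\}=\int\|P_tF\|^2\mathrm d\nu+t\mathcal E(P_tF), \tag{11}$$
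$$\iint\|u(\xi)-u(\xi')\|^2\,\nu(\mathrm d\xi)P_t(\xi,\mathrm d\xi')\le2t\mathcal E(u), \tag{12}$$
$$t\mathcal E(P_tF)\le2\big(\mathcal S_t(F)-\mathcal S_{2t}(F)\big). \tag{13}$$

The goal of this appendix is the following.

**Proposition B.1.** For all $\epsilon,A>0$ there is $C$ such that, for $t\ge d^C$,
$$\mathbb E\sup_{\|e\|=1}P_t\big(\xi,\{\xi':|\langle e,\xi'\rangle|>\epsilon\sqrt d\}\big)\le d^{-A}.$$

### B.2 Two auxiliary lemmas

Let $V$ be a vector-valued function with $\|V\|\le L$. Call a probability measure $\zeta$ *$\lambda$-pure* if, with $\bar V=\zeta(V)$,
$$\zeta\big(e^{\langle x,V-\bar V\rangle}\big)\le e^{\|x\|^2/2\lambda}\quad\text{for all }x.$$

**Lemma B.2.** A measure $\zeta$ of mass at most one is the sum of a remainder of mass at most $\epsilon$ and finitely many weighted $\lambda$-pure measures. Each weight is at least $\epsilon e^{-2\lambda L^2}$.

*Proof.* Let $x_0$ maximize $\log\zeta(e^{\langle x,V\rangle})-\|x\|^2/2\lambda$. Let $\zeta_1\propto e^{\langle x_0,V\rangle}\zeta$ be the tilted probability measure. Stationarity gives $x_0=\lambda\zeta_1(V)$. Maximality then says that $\zeta_1$ is $\lambda$-pure.

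Since $\|x_0\|\le\lambda L$, we have $\zeta\ge\zeta(1)e^{-2\lambda L^2}\zeta_1$. Subtract this piece, and repeat while the remaining mass exceeds $\epsilon$. ∎

**Lemma B.3.** For all $B,L,\epsilon>0$ there is $\Lambda$ such that the following holds as $K\to\infty$.

Let $\zeta$ be $\Lambda K$-pure, with $\|V\|^2=\varsigma+o(1)$ on its support. Put $\bar q=\min(\|\bar V\|^2,\varsigma)$. Let $F_z:\mathbb R^K\to[e^{-BK},e^{BK}]$ be at most $e^{BK}$ functions whose logarithms are $B\sqrt K$-Lipschitz.

Let $Z$ be a standard Gaussian matrix with $K$ rows, and let $g\sim\mathsf N(0,I_K)$. Put $\bar F_z(h)=\mathbb EF_z(h+\sqrt{\varsigma-\bar q}\,g)$. Then
$$\mathbb E\max_z\zeta\big(F_z(ZV)\big)\le2e^{\epsilon K}\,\mathbb E\max_z\bar F_z(\sqrt{\bar q}\,g).$$

*Proof.* After moving $\bar V$ by $o(1)$, assume $\|\bar V\|^2=\bar q$. Fix an integer $k>(3B+2)/\epsilon$, and draw $V^1,\dots,V^k$ independently from $\zeta$.

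By purity, the Gram matrix of $(\bar V,V^1-\bar V,\dots,V^k-\bar V)$ is entrywise within $\epsilon_1$ of $\mathrm{diag}(\bar q,\varsigma-\bar q,\dots,\varsigma-\bar q)$. This fails with probability at most $Ck^2e^{-c\Lambda K\epsilon_1^2}$.

When it holds, use square roots of the two Gram matrices to couple
$$(Z\bar V,ZV^1,\dots,ZV^k)\quad\text{with}\quad\big(\bar h,\ \bar h+\sqrt{\varsigma-\bar q}\,g^1,\dots,\bar h+\sqrt{\varsigma-\bar q}\,g^k\big).$$
Here $\bar h\sim\mathsf N(0,\bar qI)$ and the standard Gaussians $g^l$ are independent. The coupling errors are Gaussian, with variance $O_k(\epsilon_1)$ per coordinate.

Choose $\epsilon_1$ small and then $\Lambda$ large. All errors then have norm at most $\sqrt K/(2kB)$, outside total probability $e^{-2kBK}$. It follows that
$$\mathbb E\Big[\Big(\frac{\zeta(F_z(ZV))}{\bar F_z(Z\bar V)}\Big)^k\Big]\le e^K+1.$$
By Markov's inequality and a union bound, every ratio is at most $e^{\epsilon K}$, outside probability $e^{-2BK}$. The exceptional event contributes at most $e^{-BK}\le\bar F_z$. ∎

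### B.3 The cavity induction

For $x\in[0,v]$, let $\mathrm H_\xi(x)$ be the following statement. For all $\eta,A>0$ there is $C$ such that, for $t\ge d^C$,
$$\mathbb E\sup_zP_t\big(\xi,\{\xi':\|\xi'-z\|^2\le dx-\eta d\}\big)\le d^{-A}.$$
Let $\mathrm H_r(x)$ be the same statement for the event $\|G\xi'-z\|^2\le N\omega(x)-\eta d$.

**Lemma B.4.** For $x\in[0,v]$:

(rows) $\mathrm H_\xi(x)$ implies $\mathrm H_r(x)$;

(columns) $\mathrm H_r(x)$ implies $\mathrm H_\xi\big(\mathrm{mmse}(\delta/(\sigma^2+x))\big)$.

*Proof.* We treat both cases together. We remove a set $\Omega$ of $K=\lceil A_1\log d\rceil$ rows or columns, with submatrix $G_\Omega$. The notation is as follows.

| | rows | columns |
|---|---|---|
| target $Y$ | $r$ | $\xi$ |
| claimed error $x^+$ | $\omega(x)$ | $\mathrm{mmse}(\delta/(\sigma^2+x))$ |
| cavity vector $V$ | $\xi/\sqrt d$ | $r^-/\sqrt d$ |
| its typical squared norm $\varsigma$ | $v$ | $N\omega(v)/d$ |
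| its assumed error $x^-$ | $x$ | $N\omega(x)/d$ |
| $Z$ | $\sqrt d\,G_\Omega$ | $-\sqrt d\,G_\Omega^\top$ |

In the row case we may assume $N\ge cd$, since otherwise the event is empty.

*Step 1: reduction to $K$ coordinates.* Let $U\sim P_t(\xi,\cdot)$. By reversibility, after renaming $\eta$, we must bound the probability that an estimator $z(U,G)$ of $Y$ has squared error at most $x^+-3\eta$ per coordinate.

On that event, a uniformly random $\Omega$ has average error at most $x^+-2\eta$ with probability at least $c(\eta)$, by Markov's inequality.

Choose $\eta'\le\eta/2$ small, and put $\lambda=\delta/(\sigma^2+x)-\gamma+\eta'/\sigma^4$. In the column case, with probability $1-o(1)$ the random set also satisfies
$$\frac1K\sum_{j\in\Omega}\mathrm{mmse}_j(\lambda)\ge x^+-\eta/2. \tag{14}$$
So we may fix $\Omega$, satisfying (14) in the column case, at the cost of a constant factor.

Outside probability $e^{-K}$ we have $\|Y_\Omega\|^2\le CK$. Round $z_\Omega$ to a point $\hat z$ of a net $\mathcal N$ of a ball of radius $C\sqrt K$, with $|\mathcal N|\le e^{CK}$. It suffices to prove
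$$\mathbb Q\big(\|Y_\Omega-\hat z\|^2\le K(x^+-\eta)\big)\le Ce^{-cK}, \tag{15}$$
with $c$ independent of $A_1$. We then take $A_1$ large.

*Step 2: the cavity weight.* Let $\bar\nu=\nu^-$ for rows, and $\bar\nu=\nu^-\otimes p_\Omega$ for columns. Put $\bar{\mathbb Q}=\bar\nu\,\mathbb P_0$, $W=\mathrm d\nu/\mathrm d\bar\nu$ and $h=ZV$. Under $\bar{\mathbb Q}$, the matrix $Z$ is standard Gaussian and independent of the reduced system.

For every $B$ there is an event $\mathcal G_B$, of probability at least $1-e^{-BK}$ under both $\mathbb Q$ and $\bar{\mathbb Q}$, on which
$$\|h\|^2+\|Y_\Omega\|^2+|\log W|\le C_BK,\qquad W=e^{o(K)}\prod_{j\in\Omega}\mathsf w_j. \tag{16}$$
Here
$$\mathsf w_j=\sqrt{1+v/\sigma^2}\,e^{-h_j^2/2\sigma^2}\ \ \text{(rows)},\qquad\mathsf w_j=e^{\xi_jh_j/\sigma^2-\varsigma\xi_j^2/2\sigma^4}\ \ \text{(columns)}.$$
For rows this is immediate, since $Y_\Omega=h$. For columns,
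$$\log W=\frac{\langle\xi_\Omega,h\rangle}{\sigma^2}-\frac{\|G_\Omega\xi_\Omega\|^2}{2\sigma^2}+\frac N2\log\Big(1+\frac{\|\xi_\Omega\|^2}{d\sigma^2+\|\xi^-\|^2}\Big). \tag{17}$$
Under both laws, $\xi_\Omega\sim p_\Omega$. Outside probability $e^{-d^c}$, the reduced system is typical and $G_\Omega^\top G_\Omega=(N/d)I+o(1)$.

To bound $h$ under $\mathbb Q$, write $h=G_\Omega^\top G_\Omega\xi_\Omega-G_\Omega^\top r$. Given $(\xi,r)$, the vector $G_\Omega^\top r$ is Gaussian, with mean $\xi_\Omega\|r\|^2/\|\xi\|^2$ and covariance at most $(\|r\|^2/d)I$. This proves (16).

*Step 3: side information from the reduced system.* Draw $U^-\sim P^-_\tau(\xi^-,\cdot)$. Under $\bar{\mathbb Q}$, the law of $\xi^-$ given $(U^-,G^-)$ is $P_\tau^-(U^-,\cdot)$.

Restrict this law to typical configurations. By Lemma B.2, split it into $\Lambda K$-pure pieces and a remainder of mass at most $e^{-B_2K}$. Here $B_2=C_1+1$, with $C_1$ from (16), and $\Lambda$ is the constant needed in Step 4. Each piece has weight at least $d^{-C}$, where $C$ does not depend on $\tau$.

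Let $U'$ consist of $U^-$ and the label of the piece from which $\xi^-$ is drawn. Under $\mathbb Q$, generate $U'$ from $(\xi^-,G^-)$ by the same kernel.

Suppose some piece has $\varsigma-\|\bar V\|^2<x^--\eta'$. By Markov's inequality, it gives constant mass to $\{\|V-\bar V\|^2\le x^--\eta'/2\}$. By the induction hypothesis, such a piece exists with probability at most $e^{-B_2K}$, once $\tau$ is a large enough power of $d$.

Using (16) with $B=1$, we conclude the following. Outside $\mathbb Q$-probability $Ce^{-K}$, the label points to a piece with
$$\varsigma-\bar q\ge x^--\eta'. \tag{18}$$

*Step 4: estimators based on $(U',G)$ satisfy (15).* For small $\beta>0$ and $z\in\mathcal N$, consider
$$\prod_{j\in\Omega}\mathsf w_j\,e^{\beta(x^+-\eta-(Y_j-z_j)^2)}.$$
In the column case, integrate this against $p_\Omega$ over $\|\xi_\Omega\|^2\le C_1K$. Clip the resulting function of $h$ to $[e^{-K},e^{CK}]$, and call it $F_z(h)$. Take $C$ large enough that the upper clipping has no effect when $\|h\|^2\le C_1K$.

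The function $\log F_z$ is $C\sqrt K$-Lipschitz. For rows, this is because $F_z>e^{-K}$ forces $\|h\|\le C\sqrt K$.

Fix a piece $\zeta$ satisfying (18). By (16), the $W$-weighted probability that $\mathcal G_1$ holds and the estimator succeeds is at most $e^{o(K)}\mathbb E\max_z\zeta(F_z(ZV))$. Lemma B.3 bounds this by
$$2e^{\epsilon K+o(K)}\Big(e^{-K}+\prod_{j\in\Omega}\mathbb E^*\sup_{z_j}\mathbb E^*\big[e^{\beta(x^+-\eta-(Y_j-z_j)^2)}\,\big|\,\bar h_j\big]\Big). \tag{19}$$
Here $h_j=\bar h_j+\sqrt{\varsigma-\bar q}\,g_j$ with $\bar h_j\sim\mathsf N(0,\bar q)$. The expectation $\mathbb E^*$ is reweighted by $\mathsf w_j$, which has mean one.

We compute the Bayes risk in this scalar model. For rows, $\mathbb E^*\operatorname{Var}^*(Y_j\mid\bar h_j)=\omega(v-\bar q)\ge x^+-\eta'$.

For columns, $\bar h_j$ is a Gaussian observation of $\xi_j\sim p_j$ at signal-to-noise ratio $\bar q/\sigma^4$. This ratio is at most $\lambda$, by (18), $N\le\delta d$, and the identity
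$$\frac{\omega(v)-\omega(x)}{\sigma^4}=\frac1{\sigma^2+x}-\frac1{\sigma^2+v}.$$
By (14), the average Bayes risk is at least $x^+-\eta/2$ in both cases.

For a scalar variable $Y$ with an independent copy $Y'$, and $g\sim\mathsf N(0,1)$,
$$\sup_z\mathbb Ee^{-\beta(Y-z)^2}\le\mathbb E_g\big|\mathbb Ee^{\mathrm i\sqrt{2\beta}gY}\big|\le1-\beta\operatorname{Var}Y+\tfrac14\beta^2\,\mathbb E(Y-Y')^4.$$
The last step uses $|\varphi|\le(1+|\varphi|^2)/2$.

So the product in (19) is at most $e^{-K(\beta\eta/2-C\beta^2)}$. Choose $\beta$ small and $\epsilon=\beta\eta/8$, which fixes $\Lambda$. This proves (15) for every randomized estimator based on $(U',G)$.

*Step 5: $U$ adds almost nothing to $U'$.* For $z\in\mathcal N$, let $u_z(\xi)=\mathbb Q(\hat z=z\mid\xi,G)$. This is $P_t$ applied to an indicator, so $\mathbb E_0\mathcal E(u_z)\le1/t$ by (11).

Replacing each $u_z$ by $\mathbb E[u_z\mid U',G]$ gives a randomized estimator based on $(U',G)$. The success probability changes by at most
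$$\sum_{z\in\mathcal N}\big(\mathbb E\operatorname{Var}(u_z\mid U',G)\big)^{1/2}. \tag{20}$$
Let $\bar u_z=u_z$ for rows, and $\bar u_z=\int u_z\,\mathrm dp_\Omega$ for columns. Let $\bar{\mathcal E}$ be the Dirichlet form of $\bar\nu$. Then
$$\begin{aligned}\mathbb E\operatorname{Var}(u_z\mid U',G)&\le e^{-B_3K}+e^{C_{B_3}K}\,\mathbb E_{\bar{\mathbb Q}}\big(u_z(\xi)-\bar u_z(U^-)\big)^2,\\ \mathbb E_{\bar{\mathbb Q}}\big(u_z(\xi)-\bar u_z(U^-)\big)^2&\le2\tau\alpha^{-K}\,\mathbb E_0\bar{\mathcal E}(u_z),\\ \mathbb E_0\bar{\mathcal E}(u_z)&\le e^{-B_4K}+e^{C_{B_4}K}/t.\end{aligned}$$
The first and third lines use (16), the bound $0\le u_z\le1$, and the minimizing property of conditional expectations. The second uses (12). In the column case it also uses that a block contains $\Omega$ with probability $\alpha^K$.

Choose $B_3$, then $B_4$, and then $t\ge d^C$, each large enough. Then (20) is at most $e^{-K}$, which proves (15). ∎

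*Proof of Proposition B.1.* The statement $\mathrm H_\xi(0)$ is trivial. By (U), the iterates of $x\mapsto\mathrm{mmse}(\delta/(\sigma^2+x))$ from $0$ increase to $v$. Lemma B.4 therefore gives $\mathrm H_\xi(v)$.

If $\xi'$ is typical and $\langle e,\xi'\rangle>\epsilon\sqrt d$, then $\|\xi'-\epsilon\sqrt d\,e\|^2\le d(v-\epsilon^2/2)$. Apply this to $e$ and to $-e$. ∎

## Appendix C. Proof of Proposition 3.3

Write $\mathbb E_t$ for expectation over $(\xi,G)\sim\mathbb Q$ and $\xi'\sim P_t(\xi,\cdot)$. Put
$$R=\langle\xi,\xi'\rangle/d,\qquad T=\langle G\xi,G\xi'\rangle/d,\qquad \Gamma=P_t(\xi\xi^\top).$$
Then $\mathbb E_tR^2=d^{-2}\mathbb E_0\mathcal S_t(\xi\xi^\top)$ and $\mathbb E_tT^2=d^{-2}\mathbb E_0\mathcal S_t(G\xi\xi^\top G^\top)$. Both decrease in $t$, and $\mathbb E_tT^2\le C\mathbb E_tR^2+C/d$.

Fix a small $\epsilon$ and a large $A$. By Proposition B.1, for $t\ge d^C$ the following hold outside probability $d^{-A}$:
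$$|R|,|T|\le\epsilon,\qquad\|\Gamma\|\le\epsilon d,\qquad\operatorname{tr}\Gamma\le Cd,\qquad P_t(\xi,\text{atypical})\le\epsilon. \tag{21}$$
Below, all times lie in $[d^C,d^{\log d}]$. Atypical configurations and failures of (21) contribute $O(1/d)$ by Hölder's inequality, because $P_t$ and $E_S$ contract every $L^k$ norm.

### C.1 Rows

**Lemma C.1.** Let $c_N=\frac Nd\,\frac{\sigma^4}{(\sigma^2+v)^2}$. For each $\eta>0$ there is $C$ such that
$$\mathbb E_{Ct}T^2\le(c_N^2+\eta)\,\mathbb E_tR^2+C/d.$$

*Proof.* Put $Y=T-c_NR$ and $M=G^\top G-c_NI$. Write $\mathcal S_t(\cdot,\cdot)$ for the bilinear form. Gaussian integration by parts gives
$$\mathbb E_t[TY]=\frac1{d^3}\sum_{j,i}\mathbb E_0\,\frac{\partial}{\partial G_{ji}}\,\mathcal S_t(\xi_i\xi,\ r_jM\xi).$$
The derivative of $\nu$ is $\phi\nu$, with $\phi=-r_j\xi_i/\sigma^2$. For fixed $F,F'$, put $u=P_tF$ and $u'=P_tF'$. Differentiating (11) and polarizing gives
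$$\partial\mathcal S_t(F,F')=\mathcal S_t(\phi F,F')+\mathcal S_t(F,\phi F')-\int\phi\langle u,u'\rangle\mathrm d\nu-t\,\mathbb E_S\int\phi\langle u-E_Su,u'-E_Su'\rangle\mathrm d\nu.$$
Differentiation is justified termwise: $P_t$ is a geometric series in $\mathbb E_SE_S$, and $\phi$ has all moments.

We add the derivatives of $r_j$ and $M$, and sum over $j,i$. With $r'=G\xi'$, this gives
$$\mathbb E_t[TY]=\frac Nd\mathbb E_t[RY]-\mathbb E_t\Big[\frac{\|\xi\|^2T+\|r'\|^2R}{d\sigma^2}\,Y\Big]+\mathrm I+\mathrm{II}+O(1/d).$$
Here
$$\mathrm I=\frac1{\sigma^2d^3}\,\mathbb E\langle\Gamma\xi,\ M\Gamma G^\top r\rangle.$$
The term $\mathrm{II}$ is $t$ times the same expression with $\Gamma-E_S\Gamma$ in place of $\Gamma$, averaged over $S$.

Let $Q_t=\mathbb E_tR^2$ and $\mathcal D_t=td^{-2}\,\mathbb E_0\mathcal E(\Gamma)$. Inserting the typical norms,
$$(1+v/\sigma^2)\,\mathbb E_tY^2=\mathrm I+\mathrm{II}+o(Q_t)+O(1/d).$$
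Typicality also gives $|\mathrm{II}|\le C\mathcal D_t+C/d$.

To bound $\mathrm I$, use stationarity, (11), (12) and (21):
$$\mathbb E\|\Gamma\xi\|^2=\mathbb E_t\|\Gamma(\xi')\xi'\|^2\le2\,\mathbb E\operatorname{tr}\Gamma^3+2\,\mathbb E_t\|(\Gamma(\xi')-\Gamma(\xi))\xi'\|^2\le Cd^3(\epsilon Q_t+\mathcal D_t+1/d).$$
Also $\mathbb E\|\Gamma\|_F^2\le d^2Q_t$. By Cauchy–Schwarz,
$$|\mathrm I|\le C\sqrt{Q_t(\epsilon Q_t+\mathcal D_t+1/d)}+C/d.$$
For small $\epsilon$, these bounds give
$$\mathbb E_tT^2\le(c_N^2+\eta/2)Q_t+C\mathcal D_t+C/d.$$
By (13), one of the times $t,2t,\dots,2^{k-1}t$ has $\mathcal D\le2Q_t/k$. Apply the last bound at that time, take $k$ to be a large constant, and use monotonicity. ∎

### C.2 Columns

**Lemma C.2.** Let $\mathbb E^{(i)}_t$ refer to the system without column $i$. For each $\eta>0$ there is $C$ such that
$$\mathbb E_{Ct}R^2\le\frac1d\sum_i\Big[(1+\eta)\frac{D_i^2}{\sigma^4}\,\mathbb E^{(i)}_t[RT]+\eta\,\mathbb E_t^{(i)}R^2\Big]+\frac Cd.$$

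*Proof.* Fix $i$. Let $x$ be the $i$-th column of $G$, and put $\Xi=\xi^-/\sqrt d$ and $h=-\langle x,r^-\rangle/\sigma^2$. Up to $O(1/d)$, the left side is the average over $i$ of $\mathbb E_0\mathcal S_{Ct}(\xi_i\Xi)$.

*Step 1: truncation.* Let $\chi^-$ indicate that the reduced system is typical. Put $L=\sqrt{C_0\log d}$ and $\chi=\chi^-\mathbf 1\{|\xi_i|\le L\}$.

For large $C_0$, we may replace $\xi_i\Xi$ by $F=\chi\xi_i\Xi$, and restrict to $|\|x\|^2-N/d|\le d^{-0.4}$. This costs a factor $1+\eta$ and an additive $C/d$.

Write $\nu=W\cdot(\nu^-\otimes p_i)$. By (17), where $\chi=1$,
$$W=(1+O(d^{-1/3}))\,W_0,\qquad W_0=\exp\big(\xi_ih-\tfrac12\xi_i^2\operatorname{Var}_xh\big).$$
Put $w=\int W\,\mathrm dp_i$, $\psi=\int\chi\xi_iW\,\mathrm dp_i$ and $\Psi=\psi\,\Xi$. Since $p_i$ is centered, Jensen's inequality gives $w\ge c$ at every $\xi^-$. This pointwise bound is what limits the loss in time to a constant factor.

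For a large constant $L_1$, define
$$w_0=\max\Big\{c,\ \chi^-\min\Big(L_1,\ (1-\eta)\int_{|\xi_i|\le L_1}W_0\,\mathrm dp_i\Big)\Big\}.$$
Then $c\le w_0\le\min(w,L_1)$ and $\mathbb E_xw_0\ge(1-2\eta)\chi^-$. Also, $w_0$ is $L_1^2$-Lipschitz in $h$.

*Step 2: comparison of resolvents.* Given a test function $u$ in (11), let $\bar u=E_{\{i\}}u$. Keeping only the blocks that contain $i$,
$$\mathcal E(u)\ge\alpha\int\|u-\bar u\|^2\mathrm d\nu+\alpha c\,\mathcal E^-(\bar u).$$
Therefore
$$\mathcal S_{Ct}(F)\le\frac1{\alpha Ct}\int\|F\|^2\mathrm d\nu+\sup_{\bar u}\Big\{\int\big(2\langle\Psi,\bar u\rangle-w_0\|\bar u\|^2\big)\mathrm d\nu^--\alpha cCt\,\mathcal E^-(\bar u)\Big\}.$$
The first term has expectation $O(1/d)$.

Write $P=P_t^-$. Since $\Psi=(I+t\mathcal L^-)P\Psi$,
$$2\int\langle\Psi,\bar u\rangle\mathrm d\nu^-\le2\int\langle P\Psi,\bar u\rangle\mathrm d\nu^-+t\mathcal E^-(P\Psi)+t\mathcal E^-(\bar u).$$
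By (12),
$$\int(Pw_0)\|\bar u\|^2\mathrm d\nu^-\le(1+\eta)\int w_0\|\bar u\|^2\mathrm d\nu^-+2(1+\eta^{-1})L_1t\,\mathcal E^-(\bar u).$$
For large $C$, the terms in $\mathcal E^-(\bar u)$ are absorbed. Optimizing pointwise in $\bar u$ then bounds the supremum by
$$\mathcal Q(\Psi):=(1+\eta)\int\frac{\|P\Psi\|^2}{Pw_0}\,\mathrm d\nu^-+t\mathcal E^-(P\Psi).$$
This is a nonnegative quadratic form, and $\mathcal Q\le C\mathcal S_t^-$.

*Step 3: the linear term.* The Gaussian covariance inequality for Lipschitz functions gives
$$|\operatorname{Cov}_x(w_0,w_0')|\le L_1^4|\operatorname{Cov}_x(h,h')|=L_1^4|T|/\sigma^4,$$
where primes refer to a second configuration.

Suppose $(\xi^-,G^-)$ is typical and satisfies the last three bounds in (21). Then $\mathbb E_xPw_0\ge1-3\eta$, and
$$\operatorname{Var}_x(Pw_0)\le CL_1^4\|\Gamma^-\|_F/d\le CL_1^4\sqrt\epsilon.$$
For small $\epsilon$, it follows that $\mathbb P_x(Pw_0<1-4\eta)\le\eta^2$.

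Now $\|P(h\Xi)\|^2$ is a nonnegative quadratic form in $x$. So its second moment is at most three times its squared mean. Cauchy–Schwarz and (11) give
$$\mathbb E_0\mathcal Q(h\Xi)\le(1+O(\eta))\,\mathbb E_0\mathcal S^-_t(h\Xi)+C/d=(1+O(\eta))\,\sigma^{-4}\,\mathbb E_t^{(i)}[RT]+C/d.$$

*Step 4: the remainder.* Let $a_k=\int_{|\xi_i|\le L}\xi_i^k\,\mathrm dp_i$. Then $|a_1|\le1/d$, $a_2\le D_i$ and $|a_k|\le(Ck)^{k/2}$.

Put $\psi_0=\int_{|\xi_i|\le L}\xi_iW_0\,\mathrm dp_i$. The Hermite expansion of $W_0$ gives
$$\mathbb E_x\big[(\psi_0-a_2h)(\psi_0'-a_2h')\big]=\sum_{k\ne1}\frac{a_{k+1}^2}{k!}\Big(\frac T{\sigma^4}\Big)^k.$$
This is $O(T^2+d^{-2})$ when $|T|\le\epsilon$.

The error $\psi-\chi^-\psi_0$ is bounded in absolute value by $Cd^{-1/3}\int\chi|\xi_i|W_0\,\mathrm dp_i$. The product of two such bounds has $x$-expectation $O(d^{-2/3})$ when $|T|\le\epsilon$.

For all typical pairs, both expectations are at most $CL^2e^{CL^2}\le d^{C'}$, where $C'$ does not depend on $A$. So for large $A$, failures of (21) are negligible. The term $(1-\chi^-)a_2h$ is negligible as well. With the restriction on $\|x\|$ understood, we obtain
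$$\mathbb E_0\mathcal S_t^-\big((\psi-a_2h)\Xi\big)\le C\,\mathbb E^{(i)}_t\big[(T^2+d^{-2/3})\min(|R|,\epsilon)\big]+C/d\le C\epsilon\,\mathbb E_t^{(i)}R^2+C_\epsilon/d.$$

Finally,
$$\mathcal Q(\Psi)\le(1+\eta)D_i^2\,\mathcal Q(h\Xi)+C\eta^{-1}\mathcal S^-_t\big((\psi-a_2h)\Xi\big).$$
Take $\epsilon$ small and rename $\eta$. ∎

### C.3 Iteration

Let $M_k(t)$ be the maximum of $\mathbb E_tR^2$ over systems with at most $k\le\sqrt d$ missing columns. Combine the two lemmas using $\mathbb E[RT]\le(\mathbb ER^2\,\mathbb ET^2)^{1/2}$. The leading coefficient satisfies
$$\frac{c_Nv_2}{\sigma^4}\le\frac{\delta v_2}{(\sigma^2+v)^2}=\rho<1.$$
For small $\eta$, we therefore have
$$M_k(Ct)\le\frac{1+\rho}2\,M_{k+1}(t)+\frac Cd.$$
Since $M_k\le C$, iterating $O(\log d)$ times from $t=d^C$ gives $M_0(d^{C_*})\le C_*/d$. ∎

## Appendix D. Proof of Lemma 3.4

(a) Given $\xi$ and $S$, the rows of $G_S$ are i.i.d. $\mathsf N(0,\Sigma_{SS}/d)$. With probability $1-e^{-cd}$, we have $|S|\le2\alpha d$ and $\|\Sigma_{SS}-I\|\le\|\xi_S\|^2/(d\sigma^2)\le C\alpha$. The standard Gaussian sample covariance bound then gives a deviation of $O(\sqrt\alpha)$.

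(b) The conditional law of $\xi_S$ is proportional to
$$e^{-\|G\xi\|^2/2\sigma^2+\ell(\|\xi\|^2)}\,p_S(\mathrm d\xi_S),\qquad\ell(x)=\tfrac N2\log(d\sigma^2+x).$$
We use rejection sampling. The proposal replaces the concave function $\ell$ by its tangent at a point $x\ge0$. In the variables $\theta_S$, it is proportional to
$$e^{\langle h,\theta_S\rangle-\lambda\|\theta_S\|^2/2+\langle\theta_S,M\theta_S\rangle/2}\,\pi_0^{\otimes S}(\mathrm d\theta_S),$$
where $\|h\|\le Cd$ and
$$M=\frac{(N/d+2\epsilon_*)I-G_S^\top G_S}{\sigma^2},\qquad\lambda=\gamma+\frac{N/d+2\epsilon_*}{\sigma^2}-\frac N{d\sigma^2+x}.$$
The spectrum of $\sigma^2M$ lies in $[\epsilon_*,3\epsilon_*]$. For $\epsilon_*\le1$, we have $\lambda\in[\gamma,\gamma+(\delta+2)/\sigma^2]$. Let $\kappa$ bound $f'_\lambda$ on this interval, and take $\epsilon_*\le\sigma^2/(6\kappa)$.

As in [MW24], introduce $\varphi\mid\theta_S\sim\mathsf N(M\theta_S,M)$. Given $\varphi$, the coordinates are independent with laws $\pi_{h_i+\varphi_i,\lambda}$. The negative log-density of $\varphi$ has Hessian between $M^{-1}/2$ and $M^{-1}$. So the proposal can be sampled to accuracy $e^{-d}$ in polynomial time [DCWY19].

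It remains to bound the acceptance probability. Let $e(x)$ be the mean of $\|\xi\|^2$ under the proposal. Conditioning on $\varphi$ gives
$$\|\theta_S\|_{L^2}\le C\sqrt d+\kappa\|h\|+\kappa\|M\|\,\|\theta_S\|_{L^2}.$$
Since $\kappa\|M\|\le1/2$, we get $e(x)\le Cd^2$. Conditioning on $\varphi$ and applying the Brascamp–Lieb inequality also gives $\operatorname{Var}(\|\xi\|^2)\le C(d+e(x))$.

The function $e$ is continuous and decreasing, with $e'(x)=\ell''(x)\operatorname{Var}(\|\xi\|^2)$. So it has a fixed point $x_0\le Cd^2$, and $|e'|\le C$ to the right of $x_0$. For $x\in[x_0,x_0+1]$, this yields
$$\mathbb E(\|\xi\|^2-x)^2\le C(d+x).$$
The tangent exceeds $\ell(\|\xi\|^2)$ by at most $C(\|\xi\|^2-x)^2/(d+x)$. By Jensen's inequality, the acceptance probability for such $x$ is at least $c$.

At each attempt, draw $x$ uniformly from $[0,d^3]$. An accepted draw has the required law for every $x$, and $d^5$ attempts all fail with probability at most $e^{-d}$. All second moments above are polynomial in $d$. Input errors of size $e^{-d}$ therefore change each attempt by at most $d^Ce^{-d}$ in total variation. ∎

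## Appendix E. Proof of Theorem 2

Rescaling $\theta$ by $\sqrt\lambda$ preserves the form (3). It turns $\lambda f'_\lambda$ into the posterior variance $\mathsf D(b)$ for the observation $b=\Theta+Z$.

For the rescaled slab, put
$$\ell(b)=\log\int e^{b\theta-\theta^2/2}\mu(\mathrm d\theta),\qquad \mathsf p=\frac{qe^\ell}{1-q+qe^\ell}.$$
Then $\mathsf p'=\mathsf p(1-\mathsf p)\ell'$ and $\mathsf D=\mathsf p\,\ell''+\mathsf p(1-\mathsf p)\ell'^2$.

By symmetry and Brascamp–Lieb, $\ell'(0)=0$ and $0\le\ell''\le1$. Hence $|\ell'|\le|b|$ and $\ell'^2\le2(\ell-\ell(0))$. This gives $\mathsf D\le1+e^{-\ell(0)}/q$, which proves Assumption 1.

(a) Since $\mathbb E\,\mathsf p=q$,
$$\mathbb E\,\mathsf D^2\le2q+2\,\mathbb E\big[\mathsf p^2(1-\mathsf p)^2\ell'^4\big].$$
Let $\phi$ be the standard normal density. The density of $b$ equals both $q\phi e^\ell/\mathsf p$ and $(1-q)\phi/(1-\mathsf p)$. The function $\phi e^\ell$ is a symmetric unimodal density, so it is at most $1/(2|b|)$.

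Put $b_0^2=4\log(1/q)$. The region $|b|\le b_0$ contributes to the last expectation at most
$$qb_0^2\int_0^{b_0}(1-\mathsf p)\,\mathsf p'\,\mathrm db\le\frac{qb_0^2}2.$$
The region $|b|>b_0$ contributes at most $\frac4{27}e^{-b_0^2/4}\,\mathbb E[Z^4e^{Z^2/4}]<3q$.

Therefore $\lambda^2\,\mathbb Ef'_\lambda(B_\lambda)^2<4q\log(e^2/q)\le\delta$ for every $\lambda$. So $\rho<1$ at every solution of (4), and (U) follows.

(b) Assume (8). Let $\gamma$ solve (4), and put $x=\gamma\sigma^2=\delta-\gamma v$. Since $\gamma v\le1$, we have $\delta-1\le x<\delta$. Hence $\lambda_-<\gamma<\bar\gamma$ and $x^2\ge\delta\sigma^2\lambda_-$.

Put $\bar\kappa=\sup_bf'_{\bar\gamma}(b)$ and $t=\bar\gamma-\gamma<1/\bar\kappa$. Draw $\theta\sim\pi_{b,\gamma}$ and $\varphi\mid\theta\sim\mathsf N(t\theta,t)$. The negative log-density of $\varphi$ has second derivative at least $1/t-\bar\kappa$. Brascamp–Lieb gives $t+t^2f'_\gamma(b)\le(1/t-\bar\kappa)^{-1}$. Therefore
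$$f'_\gamma(b)\le\frac1{1/\bar\kappa-t}<\frac1{\gamma-\lambda_-},\qquad\text{and}\qquad\rho<\frac{x(\delta-x)}{\delta(x-\sigma^2\lambda_-)}\le1.$$
This holds at every solution, so (U) holds.

For the last claim, fix $b_1>0$ and let $\lambda\to\infty$ in the rescaled model. Then $\mathsf p(b_1)\to0$ and $\ell'(b_1)\to b_1$. At the point $b>b_1$ where $\mathsf p=1/2$, we have $\mathsf D\ge b_1^2/4-o(1)$. Thus $\lambda\sup_bf'_\lambda(b)\to\infty$.

On the other hand, (8) forces $\bar\gamma\sup_bf'_{\bar\gamma}(b)\le C(\delta)$ for some $\bar\gamma>\sigma^{-2}$. This is impossible for small $\sigma$. ∎
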